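\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\def\bR{\mathbb R}
\def\bE{\mathbb E}
\def\e{\varepsilon}

\begin{document}
\title[Entropy of subanalytic sets]{Entropy of subanalytic sets in Carnot--Carath\'eodory spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of balls of radius $\e$ needed to cover a bounded subanalytic subset of a real-analytic sub-Riemannian manifold is asymptotic to $c\,\e^{-q}|\log\e|^{\kappa}$, with $q$ rational and $\kappa$ an integer. No equiregularity is assumed. In particular the entropy dimension of such a set is rational, which settles a conjecture going back to Gromov. Applications include asymptotics for packing numbers and for volumes of tubes, and the existence of a limit distribution for optimal coverings.
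\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the metric size of analytic subsets of a sub-Riemannian manifold whose growth vector may jump. The main result gives the leading term of the covering number of any such set. We deduce from it that the entropy dimension is rational, and we obtain similar results for packings and tubes.

We first fix the setting. Let $M$ be a connected real-analytic manifold of dimension $n$. Let $X_1,\dots,X_m$ be real-analytic vector fields which, together with their iterated brackets, span every tangent space of $M$. For $u\in\bR^m$ put $X_u=\sum u_jX_j$. A {\it control} is an integrable function $u\colon[0,t_0]\to\bR^m$. Its {\it length} is $\int|u|\,dt$, and its {\it trajectories} are the solutions of $\dot\gamma=X_{u(t)}(\gamma)$. The {\it Carnot--Carath\'eodory distance} $d(x,y)$ is the infimum of the lengths of the controls having a trajectory from $x$ to $y$. We write $B(x,r)$ for the open balls of $d$.

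For a relatively compact set $S\subset M$, let $N(S,\e)$ be the least number of balls of radius $\e$ that cover $S$. The {\it entropy dimension} (or box dimension) of $S$ is the limit of $\log N(S,\e)/|\log\e|$ as $\e\to0$, if this limit exists. The notation $f\sim g$ means that $f(\e)/g(\e)\to1$ as $\e\to0$.

\begin{Thm}\label{t:main}
Let $S\subset M$ be a nonempty, relatively compact subanalytic set. There are $c>0$, a rational number $q\ge0$ and an integer $\kappa\ge0$ such that
\begin{equation}\label{e:main}
N(S,\e)\sim c\,\e^{-q}|\log\e|^{\kappa}.
\end{equation}
\end{Thm}

Every rational $q\ge1$ occurs, and the logarithm cannot be omitted; see Example \ref{ex:grushin}.

When the structure is equiregular, the dimension of $M$ was computed by Mitchell \cite{Mi}, and that of equiregular submanifolds by Gromov \cite{Gr}. Without equiregularity the Hausdorff and entropy dimensions can differ. The conjecture that both are rational for semianalytic sets goes back to Gromov (see \cite[\S1.3.A]{Gr} and \cite{J}). Theorem \ref{t:main} settles it.

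\begin{Cor}\label{c:dim}
The entropy dimension of a nonempty, relatively compact subanalytic subset of $M$ exists and is rational. Its Hausdorff dimension is an integer.
\end{Cor}

The assertion on the Hausdorff dimension follows by stratification from a formula of Ghezzi and Jean \cite{GJ}, and we claim no novelty for it. The entropy dimension cannot be found in that way, since it depends on how the strata approach each other.

For curves, the order of magnitude of $N(S,\e)$ was determined by Jean \cite{J}. Exact constants for certain classes of curves were found by Gauthier and Zakalyukin \cite{GZ}. For the whole manifold, rational powers and logarithms appear in the Weyl laws of Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT}. To our knowledge, neither the order of magnitude for general $S$ nor the existence of the constant $c$ was known.

The method applies to other measures of size. Let $P(S,\e)$ be the largest cardinality of a subset of $S$ whose points are at mutual distance at least $\e$. Let $S_\e=\{x: d(x,S)<\e\}$, and let $\mu$ be a positive real-analytic volume density on $M$.

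\begin{Thm}\label{t:pack}
With $S$, $q$ and $\kappa$ as in Theorem $\ref{t:main}$, there are $c',c''>0$, a rational number $p$ and an integer $\kappa'\ge0$ such that
$$
P(S,\e)\sim c'\,\e^{-q}|\log\e|^{\kappa},\qquad
\mu(S_\e)\sim c''\,\e^{p}|\log\e|^{\kappa'}.
$$
\end{Thm}

\begin{Thm}\label{t:equi}
Let $S$ be as in Theorem $\ref{t:main}$. There is a probability measure $\lambda_S$ on $\overline S$ with the following property. If $\mathcal C_\e$ is the set of centers of a covering of $S$ by balls of radius $\e$, and $\#\mathcal C_\e\sim N(S,\e)$, then the normalized counting measures of $\mathcal C_\e$ converge weakly to $\lambda_S$.
\end{Thm}

There are two obstacles to deriving these results from subanalytic geometry. The first is that $d$ need not be subanalytic, even in the Martinet case \cite{ABCK}; see also \cite{AG}. We show in Theorem \ref{t:approx} that a {\it bounded} number of iterated flows realizes $d$ up to a factor $1+\eta$, uniformly at all small scales. The proof combines the classical argument of Krener \cite{Kr} with the matching of iterated integrals that is familiar from rough path theory \cite{FV}.

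The second obstacle is that an optimal covering involves an unbounded number of points, so $N(S,\e)$ is not a subanalytic quantity. We cut $S$ into random cells, each of which needs only a bounded number of balls, and we approximate the expected total by integrals of subanalytic functions. Random partitions of this kind come from computer science \cite{CKR}, where they are also used to approximate optimization problems locally \cite{HKNO}. The integrals are then controlled by a theorem of Comte, Lion and Rolin \cite{CLR}.

The paper is organized as follows. Section \ref{s:prel} collects the facts we quote and introduces the iterated flows. The approximation of $d$ is proved in Section \ref{s:approx}. Coverings are treated in Section \ref{s:cover} and packings in Section \ref{s:pack}. In Section \ref{s:last} we derive the results stated above, and give an example and two questions.

\section{Subanalytic integrals, volumes of balls, and iterated flows}\label{s:prel}

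By Grauert's theorem \cite{Gra}, we may regard $M$ as a closed real-analytic submanifold of some $\bR^e$. We write $|x-y|$ for the Euclidean distance there.

A set or a function is called {\it definable} if it is globally subanalytic. We use the following standard facts (see \cite{DM}). Relatively compact subanalytic subsets of $M$ are definable. The restriction of an analytic map to a compact subanalytic subset of its domain is definable. Definability is preserved by first order formulas, and in particular by taking infima and suprema. A definable function of one variable $\e>0$ is given, for small $\e$, by a convergent Puiseux series with finitely many negative exponents.

We also need the integration theorem of \cite{CLR}, in the form given in \cite[Theorem 1.3]{CM}:

\medskip
\noindent{\it If $f(\e,z)$ is definable and is integrable in $z\in\bR^l$ for each $\e$, then $\int f(\e,z)\,dz$ is a polynomial in definable functions of $\e$ and logarithms of positive definable functions of $\e$.}
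\medskip

By a {\it subanalytic integral} we mean a function $F(\e)$, defined for small $\e>0$, which is a finite linear combination of integrals of definable functions over sets $K^i\times[1,2]^j$. Here $K\subset M$ is compact and subanalytic, the integrands are bounded for each fixed $\e$, and we integrate with respect to $\mu$ and Lebesgue measure. If $K$ is cut into finitely many subanalytic pieces lying in charts, the theorem above shows that $F(\e)=\sum_j A_j(\e)(\log\e)^j$, a finite sum in which the $A_j$ are Puiseux series. Hence a subanalytic integral that is positive for small $\e$ satisfies
\begin{equation}\label{e:F}
F(\e)\sim c\,\e^{-q}|\log\e|^\kappa,\qquad c>0,\quad q\in\mathbb Q,\quad \kappa\in\mathbb Z_{\ge0}.
\end{equation}

\begin{Lem}\label{l:squeeze}
Let $f(\e)>0$ for small $\e$. Suppose that for every $\eta\in(0,1)$ there are a subanalytic integral $F$ and constants $\beta,\beta'\in[1-\eta,1+\eta]$ such that, for small $\e$,
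$$
(1-\eta)f(\beta\e)\le F(\e)\le(1+\eta)f(\beta'\e).
$$
Then $f$ has an asymptotic form as in \eqref{e:F}.
\end{Lem}

\begin{proof}
The function $F$ is positive, so it satisfies \eqref{e:F}. We have
$$
F(\e/\beta')/(1+\eta)\le f(\e)\le F(\e/\beta)/(1-\eta).
$$
Thus $g(\e)=f(\e)\e^{q}|\log\e|^{-\kappa}$ is bounded above and away from zero as $\e\to0$. This property determines $q$ and $\kappa$, which are therefore independent of $\eta$. Moreover,
$$
\frac{\limsup g}{\liminf g}\le\Big(\frac{1+\eta}{1-\eta}\Big)^{1+|q|}.
$$
Let $\eta\to0$.
\end{proof}

We next recall the volume estimate of Nagel, Stein and Wainger \cite[Theorems 1 and 4]{NSW}. Let $K\subset M$ be compact and subanalytic. Let $Y_1,Y_2,\dots$ be the brackets of the $X_j$ of length at most $s_0$, with $s_0$ so large that they span the tangent spaces near $K$. Denote the length of $Y_i$ by $l_i$, and put
$$
\Lambda(x,r)=\sum_{i_1,\dots,i_n}|Y_{i_1}\wedge\dots\wedge Y_{i_n}(x)|\;r^{\,l_{i_1}+\dots+l_{i_n}}.
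$$
Then there is $C$ such that, for $x\in K$ and small $r$,
\begin{equation}\label{e:NSW}
C^{-1}\Lambda(x,r)\le\mu(B(x,r))\le C\Lambda(x,r).
\end{equation}
The function $\Lambda$ is definable on $K\times(0,1)$, and $\Lambda(x,Ar)\le A^{ns_0}\Lambda(x,r)$ for $A\ge1$.

Define a measure on $K$ by $d\mu_R=d\mu/\Lambda(\cdot,R)$, and let $K_1$ be a compact subset of the interior of $K$. If $d(x,y)\le5R$, then each of the balls $B(x,R)$, $B(y,R)$ lies in the six-fold enlargement of the other. So $\Lambda(x,R)$ and $\Lambda(y,R)$ are comparable, by \eqref{e:NSW}. It follows that there are $a,b>0$ such that
\begin{equation}\label{e:ab}
\mu_R(B(x,R/2))\ge a,\qquad \mu_R(B(x,5R))\le b
\end{equation}
for all $x\in K_1$ and all small $R$. Comparing volumes of disjoint balls, we also find for each $L\ge1$ a number $Q(L)$ such that
\begin{equation}\label{e:Q}
P\big(B(x,2L\e),\e/2\big)\le Q(L)
\end{equation}
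for all $x\in K_1$ and all small $\e$.

For $u=(u^1,\dots,u^k)\in(\bR^m)^k$, put $\|u\|=\sum|u^i|$ and define the {\it $k$th iterated flow}
$$
\Psi_k(x,u)=\exp(X_{u^k})\circ\dots\circ\exp(X_{u^1})(x),
$$
wherever the flows exist. This is the endpoint of the trajectory of a piecewise constant control of length $\|u\|$. Set
$$
\delta_k(x,y)=\inf\{\|u\|:\Psi_k(x,u)=y\}\in[0,\infty].
$$
Clearly
\begin{equation}\label{e:tri}
d\le\delta_{k+1}\le\delta_k,\qquad \delta_{k+l}(x,z)\le\delta_k(x,y)+\delta_l(y,z).
\end{equation}

Given $K$ as above, choose $r_0>0$ so small that all trajectories of length at most $2r_0$ issuing from $K$ exist and remain in a fixed compact neighborhood $K'$ of $K$. Then $\Psi_k$ is analytic near the compact set $K\times\{\|u\|\le r_0\}$. Hence
\begin{equation}\label{e:def}
\min(\delta_k,r_0)\ \text{ is definable on } K\times K\text{ for every }k.
\end{equation}

\begin{Lem}\label{l:return}
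For every $x\in M$ and $\tau>0$ there is a neighborhood $U$ of $x$ such that $\delta_{2n}<\tau$ on $U\times U$.
\end{Lem}

\begin{proof}
We claim that, for $0\le j\le n$, the map $\Psi_j(x,\cdot)$ has rank at least $j$ at some $u$ with $\|u\|<\tau/2$. This is trivial for $j=0$. Assume it for some $j<n$. Then $\Psi_j(x,\cdot)$ embeds a small $j$-dimensional disc through $u$ as a submanifold $Z\subset M$. If all the $X_i$ were tangent to $Z$, their brackets would be tangent as well, which is impossible. So, after moving $u$ slightly in the disc, some $X_i$ is not tangent to $Z$ at $\Psi_j(x,u)$. Then $\Psi_{j+1}(x,\cdot)$ has rank at least $j+1$ at $(u,0)$. This proves the claim.

Take such a $u$ for $j=n$, and let $\bar u=(-u^n,\dots,-u^1)$. Then $\Psi_{2n}(x,u,\bar u)=x$. The map $v\mapsto\Psi_{2n}(x,v,\bar u)$ is a submersion at $u$, since it is $\Psi_n(x,\cdot)$ followed by a local diffeomorphism. By the implicit function theorem, for $x',y'$ near $x$ the equation $\Psi_{2n}(x',v,\bar u)=y'$ has a solution $v$ with $\|v\|<\tau/2$.
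\end{proof}

In particular we recover the Chow--Rashevskii theorem: $d$ is finite and defines the topology of $M$.

\section{Approximation of the distance by subanalytic functions}\label{s:approx}

The goal of this section is the following result.

\begin{Thm}\label{t:approx}
For every compact set $K\subset M$ and every $\eta>0$ there is an integer $k$ such that
$$
d\le\delta_k\le(1+\eta)\,d\quad\text{on }K\times K.
$$
\end{Thm}

We prepare the proof with three lemmas. The first is the additive version of the theorem.

\begin{Lem}\label{l:add}
For every compact $K\subset M$ and every $\eta>0$ there is $k$ such that $\delta_k<d+\eta$ on $K\times K$.
\end{Lem}

\begin{proof}
Fix $x,y\in K$. By Lemma \ref{l:return} they have neighborhoods $U$ and $V$ such that $\delta_{2n}<\eta/5$ on $U\times U$ and on $V\times V$. Choose a control of length less than $d(x,y)+\eta/5$ leading from $x$ to $y$, and approximate it in $L^1$ by piecewise constant controls. The endpoint depends continuously on the control. We thus obtain $l$ and $y_1\in V$ with $\delta_l(x,y_1)<d(x,y)+\eta/5$. For $x'\in U$ and $y'\in V$, \eqref{e:tri} gives
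$$
\delta_{l+4n}(x',y')<d(x,y)+3\eta/5<d(x',y')+\eta.
$$
Finitely many of the sets $U\times V$ cover $K\times K$.
\end{proof}

\begin{Lem}\label{l:holder}
For every compact $K\subset M$ there are $C,\alpha>0$ such that $\delta_{2n}(x,y)\le C|x-y|^\alpha$ whenever $x,y\in K$ are sufficiently close.
\end{Lem}

\begin{proof}
We may enlarge $K$ so that it is subanalytic. By \eqref{e:def}, the function
$$
\omega(t)=\sup\{\min(\delta_{2n}(x,y),r_0): x,y\in K,\ |x-y|\le t\}
$$
is definable. It tends to $0$ with $t$, by Lemma \ref{l:return} and compactness. Its Puiseux expansion gives $\omega(t)\le Ct^\alpha$ for small $t$.
\end{proof}

For a control $u$ and a word $I=(i_1,\dots,i_j)$, put
$$
\sigma_I(u)=\int_{t_1<\dots<t_j}u_{i_1}(t_1)\cdots u_{i_j}(t_j)\,dt_1\cdots dt_j.
$$

\begin{Lem}\label{l:sign}
For every integer $s\ge1$ and every $\eta>0$ there is $k$ with the following property. For each control $u$ of length $r>0$ there is a piecewise constant control $v$, with at most $k$ pieces and of length at most $(1+\eta)r$, such that $\sigma_I(v)=\sigma_I(u)$ for all $|I|\le s$.
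\end{Lem}

\begin{proof}
Since $\sigma_I(ru)=r^{|I|}\sigma_I(u)$, we may assume that $r=1$. Let $\mathcal T$ be the free associative algebra on $e_1,\dots,e_m$, truncated above degree $s$. Let $\mathfrak g\subset\mathcal T$ be the Lie algebra generated by the $e_i$. Then $G=\exp\mathfrak g$ is a connected Lie group and is closed in $\mathcal T$. The left invariant fields $g\mapsto ge_i$ are bracket generating on $G$. The trajectory of $u$ issuing from $1\in G$ ends at
$$
g(u)=1+\sum_{1\le|I|\le s}\sigma_I(u)\,e_{i_1}\cdots e_{i_{|I|}}.
$$
As $u$ ranges over the controls of length one, the points $g(u)$ lie in a compact subset of $G$ and are at distance at most one from $1$. Apply Lemma \ref{l:add} to $G$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t:approx}$]
We may assume that $K$ is subanalytic and $\eta<1$. Let $K'$ and $r_0$ be as in Section \ref{s:prel}, and let $\alpha$ be given by Lemma \ref{l:holder} for $K'$. Choose $s$ with $(s+1)\alpha\ge2$, and let $k$ be given by Lemma \ref{l:sign}.

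Let $\varphi$ be a coordinate function of $\bR^e$. Consider a trajectory from $x\in K$ to $y$ of a control $u$ of length $r\le2r_0$. Applying the identity $\frac{d}{dt}\psi(\gamma)=\sum u_i(X_i\psi)(\gamma)$ repeatedly, we get
\begin{equation}\label{e:taylor}
\varphi(y)=\varphi(x)+\sum_{1\le|I|\le s}\sigma_I(u)\,(X_{i_1}\cdots X_{i_{|I|}}\varphi)(x)+O(r^{s+1}).
\end{equation}
The constant in the remainder depends only on $K'$, $s$ and the vector fields.

Now let $x\ne y$ be points of $K$ with $d(x,y)$ small. Join them by a control $u$ of length $r\le(1+\eta)d(x,y)$. Let $v$ be given by Lemma \ref{l:sign}, and let $y'\in K'$ be the endpoint of its trajectory from $x$. Then $\delta_k(x,y')\le(1+\eta)r$. By \eqref{e:taylor} for $u$ and for $v$, we have $|y-y'|=O(r^{s+1})$. Lemma \ref{l:holder} gives $\delta_{2n}(y',y)=O(r^2)$. Hence there is $r_1>0$ such that
$$
\delta_{k+2n}(x,y)\le(1+2\eta)r\le(1+2\eta)(1+\eta)\,d(x,y)
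$$
whenever $d(x,y)\le r_1$. For the pairs with $d(x,y)>r_1$, use Lemma \ref{l:add} with $\eta r_1$ in place of $\eta$. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Covering numbers and subanalytic integrals}\label{s:cover}

In this section and the next, $S$ is a nonempty, relatively compact subanalytic set. We fix a compact neighborhood $K_1$ of $\overline S$ and a compact subanalytic neighborhood $K$ of $K_1$. The constants $a$, $b$, $Q(L)$ and $r_0$ are those of Section \ref{s:prel}. We shall prove the following.

\begin{Thm}\label{t:cover}
For every $\eta\in(0,1/10)$ there is a subanalytic integral $F$ such that, for small $\e$,
$$
(1-2\eta)\,N(S,\e)\le F(\e)\le(1+2\eta)\,N\big(S,\e/(1+\eta)\big).
$$
\end{Thm}

Given $\eta$, we choose $T$, $L$ and $\theta$, in this order, so that
\begin{equation}\label{e:const}
e^{-aT}\le\eta,\qquad L\ge1/\eta,\qquad 7bT/L\le\eta,\qquad \theta=1/L.
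\end{equation}
By Theorem \ref{t:approx} and \eqref{e:def}, there is a definable function $\delta$ on $K\times K$ with
\begin{equation}\label{e:delta}
\min(d,r_0)\le\delta\le(1+\theta)\,d.
\end{equation}
From now on $R=L\e$, and $\e$ is small in terms of all these choices. In particular $5R<r_0$, and all points at distance less than $10R$ from $S$ lie in $K_1$.

Let $\Omega=K\times[1,2]$, with the finite measure $\nu=T\mu_R\otimes dt$. For $\xi=(x,t)\in\Omega$, put
$$
D_\xi=\{y\in K:\delta(x,y)<tR\}\subset B(x,2R).
$$
Let $\Pi$ be a Poisson process on $\Omega$ with intensity $\nu$. Almost surely it is a finite set of distinct points. We order $\Omega\subset\bR^{e+1}$ lexicographically, and define the {\it cell} of $\xi\in\Pi$ by
$$
C_\xi=D_\xi\setminus\bigcup_{\xi'\in\Pi,\ \xi'<\xi}D_{\xi'}.
$$
The cells are disjoint, and their union is the union of the sets $D_\xi$, $\xi\in\Pi$. We say that $\xi$ {\it cuts} a set $B$ if $D_\xi$ meets $B$ but does not contain it. Let $Z(B)$ be the number of points of $\Pi$ that cut $B$.

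\begin{Lem}\label{l:cut}
Let $B=B(c,\rho)$ be a ball that meets $S$, with $\rho\le2\e$. The following hold.

{\rm (i)} With probability at least $1-\eta$, the ball $B$ is contained in $D_\xi$ for some $\xi\in\Pi$.

{\rm (ii)} $\bE Z(B)\le\eta$.

{\rm (iii)} The ball $B$ meets at most $1+Z(B)$ cells.
\end{Lem}

\begin{proof}
If $x\in B(c,R/2)$, then $B\subset D_{(x,t)}$ for every $t$, because $(1+\theta)(R/2+2\e)<R$. By \eqref{e:ab}, the set $B(c,R/2)\times[1,2]$ has $\nu$-measure at least $aT$. It therefore misses $\Pi$ with probability at most $e^{-aT}\le\eta$. This proves (i).

If $(x,t)$ cuts $B$, then \eqref{e:delta} gives
$$
d(x,c)-2\e<tR\le(1+\theta)\big(d(x,c)+2\e\big).
$$
Thus $d(x,c)+2\e<3R$. For each such $x$, the number $t$ is confined to an interval of length at most $(4\e+3\theta R)/R=7/L$. By \eqref{e:ab}, the set of points that cut $B$ has $\nu$-measure at most $7bT/L\le\eta$. This proves (ii).

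Finally, if $C_\xi$ meets $B$ and $\xi$ does not cut $B$, then $\xi$ is the first point of $\Pi$ for which $D_\xi\supset B$. This proves (iii).
\end{proof}

For $A\subset S$, let $N_\delta(A)$ be the least number of sets $\{y\in K:\delta(c,y)<\e\}$, $c\in K$, that cover $A$. By \eqref{e:delta},
\begin{equation}\label{e:Nd}
N(A,\e)\le N_\delta(A)\le N\big(A,\e/(1+\theta)\big).
\end{equation}
Consider the random variable
$$
Y=\sum_{\xi\in\Pi}N_\delta(S\cap C_\xi).
$$

\begin{Lem}\label{l:EY}
We have $(1-\eta)N(S,\e)\le\bE Y\le(1+\eta)N\big(S,\e/(1+\theta)\big)$.
\end{Lem}

\begin{proof}
Fix an optimal covering of $S$ by balls of radius $\e$. Keep those of its balls that are not contained in the union of the cells, and add an optimal covering of each set $S\cap C_\xi$. The result covers $S$. By \eqref{e:Nd} and Lemma \ref{l:cut} (i), we get $N(S,\e)\le\bE Y+\eta N(S,\e)$.

Next, fix an optimal covering $\mathcal B$ of $S$ by balls of radius $\e/(1+\theta)$. By \eqref{e:Nd}, $N_\delta(S\cap C_\xi)$ is at most the number of balls of $\mathcal B$ that meet $C_\xi$. Summing over $\xi$ and using Lemma \ref{l:cut} (iii), we obtain $Y\le\sum_{B\in\mathcal B}(1+Z(B))$. Now apply Lemma \ref{l:cut} (ii).
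\end{proof}

In view of Lemma \ref{l:EY} and the inequality $\theta\le\eta$, Theorem \ref{t:cover} is reduced to the next lemma.

\begin{Lem}\label{l:int}
There is a subanalytic integral $F$ with $|\bE Y-F(\e)|\le\eta N(S,\e)$ for small $\e$.
\end{Lem}

\begin{proof}
For $j\ge0$ and $\xi=(x,t),\xi_1,\dots,\xi_j\in\Omega$, put
$$
G_j(\e;\xi,\xi_1,\dots,\xi_j)=N_\delta\Big((S\cap D_\xi)\setminus\bigcup_{i:\,\xi_i<\xi}D_{\xi_i}\Big).
$$
This vanishes unless $x\in S_{2R}$. It is at most $Q(L)$. Indeed, a maximal $\e/2$-separated subset of the set in parentheses has at most $Q(L)$ points by \eqref{e:Q}, and the balls of radius $\e/2$ about these points cover that set. For each fixed integer $l$, the condition $G_j\le l$ is expressed by a first order formula in $S$, $K$ and $\delta$. Since $G_j$ takes finitely many values, it is definable as a function of all its arguments, including $\e$.

Let
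$$
W_x=\{(x',t')\in\Omega:\delta(x,x')<5R\},\qquad w(x)=\nu(W_x).
$$
For $x\in S_{2R}$ we have $w(x)\le bT$, by \eqref{e:ab}. If $D_\xi$ meets $D_{(x',t')}$, then $d(x,x')<4R$, and so $(x',t')\in W_x$. Hence the cell of $\xi$ depends only on the points of $\Pi$ in $W_x$.

The Mecke formula \cite[Theorem 4.1]{LP} states that
$$
\bE\sum_{\xi\in\Pi}f(\xi,\Pi\setminus\{\xi\})=\int_\Omega\bE f(\xi,\Pi)\,d\nu(\xi)
$$
for measurable $f\ge0$. The number of points of $\Pi$ in $W_x$ has the Poisson distribution with mean $w(x)$. Given this number, the points are independent and distributed proportionally to $\nu$. Therefore
$$
\bE Y=\int_\Omega e^{-w(x)}\sum_{j\ge0}\frac1{j!}\int_{W_x^j}G_j\,d\nu^j\,d\nu(\xi).
$$
Expand the exponential, and write $w(x)^l$ as an integral over $W_x^l$. This gives
\begin{equation}\label{e:series}
\bE Y=\sum_{j,l\ge0}\frac{(-1)^l}{j!\,l!}\int_\Omega\int_{W_x^{j+l}}G_j(\e;\xi,\xi_1,\dots,\xi_j)\,d\nu^{j+l}\,d\nu(\xi).
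\end{equation}
The density of $\nu$ and the family $W_x$ are definable, so each term is a subanalytic integral.

It remains to truncate the series. If we enlarge the balls of an optimal $\e$-covering of $S$ to radius $5R$, they cover $S_{2R}$. Thus $\nu(S_{2R}\times[1,2])\le bT\,N(S,\e)$. The terms of \eqref{e:series} with $j+l>J$ therefore have total absolute value at most
$$
Q(L)\,bT\,N(S,\e)\sum_{i>J}\frac{(2bT)^i}{i!}.
$$
This also justifies the rearrangement in \eqref{e:series}. Choose $J$, independently of $\e$, so that the bound is at most $\eta N(S,\e)$. Let $F$ be the sum of the terms with $j+l\le J$.
\end{proof}

\section{Packing numbers}\label{s:pack}

We keep the notation of Section \ref{s:cover} and prove the counterpart of Theorem \ref{t:cover} for packings. We shall use the elementary inequalities
\begin{equation}\label{e:NP}
N(S,\e)\le P(S,\e)\le N(S,\e/2).
\end{equation}

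\begin{Thm}\label{t:packint}
There is a constant $C$ such that, for every $\eta\in(0,1/10)$, some subanalytic integral $F$ satisfies
$$
(1-2\eta)\,P(S,\e)\le F(\e)\le(1+C\eta)\,P\big(S,\e/(1+\eta)\big)
$$
for small $\e$.
\end{Thm}

\begin{proof}
For $A\subset S$, let $P_\delta(A)$ be the largest cardinality of a subset of $A$ on which $\delta(y,y')\ge\e$ for all $y\ne y'$. Put $Y'=\sum_{\xi\in\Pi}P_\delta(S\cap C_\xi)$.

Fix a subset of $S$ realizing $P(S,\e)$. By \eqref{e:delta}, any two of its points satisfy $\delta\ge\e$. By Lemma \ref{l:cut} (i), each of its points lies in some cell with probability at least $1-\eta$. Hence $\bE Y'\ge(1-\eta)P(S,\e)$.

For the upper bound, choose sets $E_\xi\subset S\cap C_\xi$ realizing $P_\delta(S\cap C_\xi)$, and let $E$ be their union. The points of each $E_\xi$ are at mutual distance at least $\e/(1+\theta)$. Fix an optimal covering of $S$ by balls $B(c,\e)$, and write $Z_c=Z(B(c,2\e))$. Whenever $Z_c\ge1$, delete from $E$ all of its points in $B(c,\e)$.

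By \eqref{e:Q} and Lemma \ref{l:cut} (iii), at most $Q(1)(1+Z_c)\le2Q(1)Z_c$ points are deleted for such a $c$. A surviving point $y$ lies in some $B(c,\e)$ with $Z_c=0$. Then $B(c,2\e)$ meets only one cell, so every point of $E$ at distance less than $\e$ from $y$ belongs to the same $E_\xi$ as $y$. The survivors are therefore at mutual distance at least $\e/(1+\theta)$. By Lemma \ref{l:cut} (ii),
$$
\bE Y'\le P\big(S,\e/(1+\theta)\big)+2Q(1)\,\eta\,N(S,\e).
$$

Finally, $P_\delta$ is bounded by $Q(L)$ on subsets of $S\cap D_\xi$, it vanishes on the empty set, and each condition $P_\delta\le l$ is first order. These are the only properties of $N_\delta$ used in Lemma \ref{l:int}. So there is a subanalytic integral $F$ with $|\bE Y'-F|\le\eta N(S,\e)$. By \eqref{e:NP}, the theorem holds with $C=2Q(1)+1$.
\end{proof}

\section{Proofs of the results in the introduction, and final remarks}\label{s:last}

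Theorem \ref{t:main} follows from Theorem \ref{t:cover} and Lemma \ref{l:squeeze}; we have $q\ge0$ because $N(S,\e)\ge1$.

The first assertion of Theorem \ref{t:pack} follows in the same way from Theorem \ref{t:packint}, and \eqref{e:NP} shows that the exponents agree with those in \eqref{e:main}. For the second assertion, take $\delta$ as in \eqref{e:delta} and let $F(\e)$ be the volume of the definable set
$$
\{y\in K:\delta(x,y)<\e\text{ for some }x\in S\}.
$$
Then $\mu(S_{\e/(1+\theta)})\le F(\e)\le\mu(S_\e)$, and Lemma \ref{l:squeeze} applies once more.

\begin{proof}[Proof of Corollary $\ref{c:dim}$]
By Theorem \ref{t:main}, the entropy dimension exists and equals $q$.

Let $H^j_x$ be the span at $x$ of the brackets of length at most $j$, with $H^0_x=0$. Suppose that $Z$ is a submanifold along which all the numbers $\dim H^j_x$ and $n_j=\dim(H^j_x\cap T_xZ)$ are constant. Ghezzi and Jean \cite{GJ} show that the Hausdorff dimension of $Z$ is then the integer $\sum_j j(n_j-n_{j-1})$.

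Decompose $S$ into finitely many definable analytic submanifolds. On each of them the numbers above are definable functions, so they are locally constant outside a definable set of smaller dimension. By induction on the dimension, $S$ is a finite union of submanifolds $Z$ of the above kind. Its Hausdorff dimension is the largest of their dimensions.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t:equi}$]
By Theorem \ref{t:main}, the limit
$$
h(A)=\lim_{\e\to0}N(S\cap A,\e)/N(S,\e)
$$
exists for every compact subanalytic $A\subset M$. Only $o(N(S,\e))$ of the balls centered in $\mathcal C_\e$ can miss $S$, and we discard these. Let $\lambda$ be a weak limit of the normalized counting measures along a sequence $\e\to0$. It is a probability measure on $\overline S$. It suffices to show that, for every open set $U$,
\begin{equation}\label{e:lambda}
\lambda(U)=\sup\{h(A):A\subset U\text{ compact and subanalytic}\},
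\end{equation}
since the right side depends neither on the sequence nor on $\mathcal C_\e$.

Let $A\subset U$ be compact and subanalytic. For small $\e$, the centers of the balls that meet $A$ lie in a fixed compact neighborhood of $A$ inside $U$. Hence $h(A)\le\lambda(U)$.

Conversely, let $V$ be open and relatively compact in $U$, and let $A\subset U$ be a compact subanalytic neighborhood of $\overline V$. For small $\e$, we still have a covering of $S$ if we replace the balls centered in $V$ by an optimal covering of $S\cap A$. Thus
$$
N(S,\e)\le\#\mathcal C_\e-\#(\mathcal C_\e\cap V)+N(S\cap A,\e).
$$
This gives $\lambda(V)\le h(A)$. Letting $V$ exhaust $U$, we obtain \eqref{e:lambda}.
\end{proof}

\begin{Ex}\label{ex:grushin}{\rm
On $\bR^2$ take $X_1=\partial_x$ and $X_2=x^l\partial_y$, where $l\ge1$ is an integer. For rational $\beta\in[1,l]$, consider the semialgebraic arc $S=\{(x,x^\beta):0\le x\le1\}$. The metric is Riemannian where $x\ne0$, so $S$ has Hausdorff dimension one.

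As is well known, the ball of radius $\e$ about $(x,y)$ is comparable to a rectangle with sides $\e$ and $\e(|x|+\e)^l$. Since $\beta\le l$, an increment $\e(x+\e)^l$ of $y$ along $S$ changes $x$ by $O(\e)$. Hence $N(S,\e)$ is comparable to
$$
\int_0^1\frac{dy}{\e\,(y^{1/\beta}+\e)^l}.
$$
This has order $\e^{-(1+l-\beta)}$ if $\beta<l$, and order $\e^{-1}|\log\e|$ if $\beta=l$. So every rational $q\ge1$ occurs in \eqref{e:main}, and $\kappa$ may be positive. No other positive value of $q$ is possible, since an infinite bounded subanalytic set contains an arc.}
\end{Ex}

\begin{Rem}{\rm
The results apply to any bracket generating real-analytic subbundle $H\subset TM$ with a real-analytic metric. Indeed, by Cartan's Theorem A there is an analytic surjection $\pi\colon M\times\bR^m\to H$. The images of the standard basis under $(\pi\pi^*)^{-1/2}\pi$ are analytic vector fields that define the given distance.}
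\end{Rem}

We end with two questions that our argument does not answer. The number of variables in the integrals of Lemma \ref{l:int} grows as $\eta\to0$, and so we obtain no rate of convergence in \eqref{e:main}.

\medskip
{\bf Question 1:} {\it If $\kappa=0$, is $N(S,\e)=c\,\e^{-q}+O(\e^{-q'})$ for some $q'<q$?}
\medskip

The second question concerns the limit distribution in Theorem \ref{t:equi}.

\medskip
{\bf Question 2:} {\it Is there a subanalytic stratification of $\overline S$ such that $\lambda_S$ has a continuous density on each stratum?}

\end{document}
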